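# Finite-time blow-up for wave maps into targets without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sterbenz and Tataru proved that wave maps from $\mathbb R^{1+2}$ into a closed manifold are globally regular below the least energy of a harmonic sphere. We show that this threshold is sharp for every closed target surface, and for generic metrics on every closed manifold of higher dimension. We also obtain blow-up for every metric on every closed non-aspherical three-manifold, and for every Kähler metric on a Fano manifold. The initial data are $C^\infty$. The singularity can be placed at any point of any domain surface.

## 1. Introduction

Let $(\Sigma,g)$ be a smooth Riemannian surface. Let $N$ be a closed connected Riemannian $n$-manifold, isometrically embedded in a Euclidean space. A wave map is a solution $u(t,\cdot):\Sigma\to N$ of
$$\mathcal T(u):=-D_t\partial_tu+\tau_g(u)=0,$$
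where $\tau_g$ is the tension field. Its energy is $\frac12\int(|\partial_tu|^2+|\nabla u|_g^2)$. Let $E_*(N)\in(0,\infty]$ be the infimum of the energies of nonconstant harmonic maps $S^2\to N$.

For $\Sigma=\mathbb R^2$, the threshold theorem [ST, Corollary 1.4] gives global regularity for energies below $E_*(N)$. We study its converse:

*If $N$ contains a harmonic sphere, do some wave maps into $N$ blow up in finite time, and do they do so at energies arbitrarily close to $E_*(N)$?*

### Previous results

For the round two-sphere the answer is yes. Equivariant blow-up was constructed by Krieger, Schlag and Tataru [KST], Rodnianski and Sterbenz [RS], and Raphaël and Rodnianski [RR]. Cârstea [Ca] treated targets that are surfaces of revolution, and Shahshahani [Sh] treated the round sphere as domain.

Later work on the round target gives blow-up with prescribed radiation [JLR], stability under non-equivariant perturbations [KMS], and bubble trees [JK, KP]. Engelstein and Mendelson [EM] study bubbling for a specially built target under a symmetry ansatz.

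These constructions all start from a symmetry reduction, and they pass to other targets through totally geodesic immersions. To my knowledge, finite-time blow-up was not known without such a reduction, even for a triaxial ellipsoid.

### New results

Write $S^2=\mathbb R^2_y\cup\{\infty\}$. A harmonic map $Q:S^2\to N$ is weakly conformal. Its Jacobi fields are the smooth sections of $Q^*TN$ over $S^2$ annihilated by
$$JZ=D_kD_kZ+\mathrm{Rm}(Z,\partial_kQ)\partial_kQ .$$

**Definition.** $Q$ is *admissible* if $dQ(\infty)\neq0$ and every Jacobi field vanishing to order at least two at $\infty$ is a linear combination of $\partial_1Q$ and $\partial_2Q$.

An admissible sphere may be unstable, and it may have other Jacobi fields, integrable or not. After a translation of $y$ we always assume
$$\int_{\mathbb R^2} y\,|\nabla Q|^2\,dy=0.\tag{1}$$

**Theorem 1.** *Let $Q$ be admissible and $p=Q(\infty)$. Let $x$ be normal coordinates at any point of $\Sigma$, and set*
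$$\lambda(t)=e^{-(\log t)^2},\qquad Q_\lambda(x)=Q(x/\lambda(t)).$$
*There are $t_0>0$ and a smooth map $u:(0,t_0]\times\Sigma\to N$ which is a wave map on $\{|x|\le t\}$, equals $p$ outside $\{|x|\le2t\}$, and satisfies*
$$\|u-Q_\lambda\|_{L^\infty(|x|\le2t)}+\|\nabla_x(u-Q_\lambda)\|_{L^2(|x|\le2t)}+\|\partial_tu\|_{L^2}\lesssim\lambda^{1/2}.\tag{2}$$

The smooth data $(u(t_1),-\partial_tu(t_1))$ have energy tending to $E(Q)$ as $t_1\to0$. By finite speed of propagation, a smooth solution with these data equals $u(t_1-t)$ on $|x|\le t_1-t$. By (2), it cannot extend continuously to the tip of this cone. So it blows up by time $t_1$.

Say that $N$ *has blow-up at level $E$* if, on every $\Sigma$ and for every $\delta>0$, some smooth data of energy less than $E+\delta$, constant outside a small disc, blow up in finite time.

**Theorem 2.**

(a) *For every metric on $N=S^2$ or $\mathbb{RP}^2$, there is blow-up at level $E_*(N)$, which is the area of the universal cover.*

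(b) *If $n\ge3$, then for a residual set of smooth metrics on $N$, either $E_*(N)=\infty$ or there is blow-up at level $E_*(N)$.*

(c) *If $n=3$ and $N$ is not aspherical, there is blow-up at some finite level for every metric.*

(d) *The same holds for every Kähler metric on a uniruled projective manifold, in particular on a Fano manifold.*

The remaining closed surfaces contain no harmonic spheres. Together with [ST], Theorem 2 therefore answers the question for all target surfaces and for generic targets in every dimension. In these cases the infimum of the energies of blow-up solutions on $\mathbb R^{1+2}$ is exactly $E_*(N)$. For non-generic metrics with $n\ge3$, I do not settle the question beyond Theorem 1 and parts (c) and (d).

### Method

The starting point is the idea of Nahas and Shahshahani [NS] for the quintic wave equation. They place the flat soliton on the tangent space and treat the geometry as a higher-order error in the two-region renormalization of Krieger, Schlag and Tataru. We apply this both to the domain and to the target near $p$.

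Without symmetry there is no ODE reduction and no explicit spectral theory. We replace them in three steps.

1. The inner problem is solved by Fredholm theory on $S^2$. Its obstructions are cancelled by solutions growing at most quadratically.
2. These growing solutions are matched to incoming waves with a prescribed 2-jet along the world line of the bubble.
3. An energy estimate that loses only a power of $\lambda$ turns the approximate solution into an exact one.

Because $\lambda$ vanishes to infinite order, no singularity forms on the light cone.

Several ingredients have precedents. Matched expansions are used in this way by Perelman [Pe]. Cancelling kernel projections by radiation appears in Kadar [Ka], and superpolynomial rates appear in [JK, Ka]. The multiplier in §6 is a version of the energy–virial functionals of [RSz, Je]. The shooting argument in §7 follows [CMM].

## 2. Theorem 1 implies Theorem 2

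**Lemma 3.** *A harmonic immersion $Q:S^2\to N$ is admissible if no nonzero normal Jacobi field of the area functional vanishes to second order at $\infty$.*

*Proof.* Let $JZ=0$ and $Q_s=\exp_Q(sZ)$. The tension field of $Q_s$ is $O(s^2)$. Hence the coefficients of $s^0$ and $s^1$ in its Hopf differential are holomorphic quadratic differentials on $S^2$, and they vanish. So $Q_s$ is conformal up to $O(s^2)$, and its mean curvature is $O(s^2)$. Thus $Z^\perp$ is a Jacobi field for area.

If $Z$ vanishes to second order at $\infty$, then $Z^\perp=0$ and $Z=dQ(X)$. The vanishing of the linearized Hopf differential says that $X$ is conformal. A conformal field with a double zero at $\infty$ is constant in the coordinate $y$. ∎

**(a)** Uniformization gives a conformal covering $Q:S^2\to N$, which is admissible by Lemma 3. Every harmonic sphere lifts to a holomorphic or antiholomorphic map into the universal cover. Hence $E(Q)=E_*(N)$.

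**(b)** We use two bumpy metric theorems. For generic metrics in dimension at least three:

- A minimal two-sphere that is not a branched cover of a minimal two-sphere of smaller area has no branch points ([Mo, Theorem 5.1.1], as stated in [MR, §1]).
- No closed immersed minimal submanifold has a nonzero normal Jacobi field [Wh, Theorem 2.1].

For such a metric, every nonconstant harmonic sphere of energy less than $2E_*(N)$ is immersed, and it is admissible by Lemma 3.

**(c)** There is an immersed minimal sphere of area index at most one. If $\pi_2(N)\ne0$, a least-area homotopically nontrivial sphere exists, and it is embedded or double covers an embedded projective plane [MY]. It is stable. If $\pi_2(N)=0$, the universal cover is compact, since otherwise it would be contractible. By the Poincaré conjecture it is $S^3$. Every Riemannian three-sphere contains an embedded minimal sphere of index at most one, by the Simon–Smith theorem with the index bound of [MN, §3].

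A nonzero normal Jacobi field of this sphere is a first or second eigenfunction of a scalar Schrödinger operator on $S^2$. By Courant's theorem it has at most two nodal domains. At a zero of order at least two, four or more nodal arcs would meet, and on $S^2$ this forces at least three nodal domains [Ch]. So Lemma 3 applies.

**(d)** There is a rational curve with $Q^*TN\cong\mathcal O(2)\oplus\mathcal O(1)^a\oplus\mathcal O^b$ [Ko, IV.2.9]. Its differential maps $TS^2$ isomorphically onto $\mathcal O(2)$. In a Kähler manifold, the second variation of energy at a holomorphic map is a positive multiple of $\|\bar\partial Z\|_{L^2}^2$. So Jacobi fields are holomorphic sections. Those with a double zero at $\infty$ form one complex line, which consists of the translations. ∎

The rest of the paper proves Theorem 1.

## 3. Two linear problems

Set
$$r=|x|,\quad y=x/\lambda,\quad R=|y|,\quad \Lambda=y\cdot\nabla_y,\quad \kappa=\frac{\lambda'}{\lambda}=\frac{2|\log t|}{t},\quad \varepsilon=\kappa\lambda .$$
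Let $\theta$ be the polar angle and $\langle R\rangle=(1+R^2)^{1/2}$. Fix a smooth cutoff $0\le\chi\le1$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

Time is always small. We extend $g$ from a small disc to a metric on $\mathbb R^2$ that is Euclidean far away. It satisfies $g_{ij}=\delta_{ij}+O(r^2)$. Near $p$ we use normal coordinates on $N$, with $p=0$.

Let $\mathcal R$ be the ring of germs at $t=0^+$ of smooth functions each of whose derivatives is $O(t^{-C})$ for some $C$. It contains $\kappa$ and $\log\lambda$. For $\gamma>0$ and any $C$, the function $t^{-C}\lambda^\gamma$ is increasing near $0$ and tends to $0$. Also
$$\lambda(3t)\le t^{-3}\lambda(t).\tag{3}$$

A *term of order $m\in\mathbb Z$* is an expression $R^mP(\log R,\theta)$, where $P$ is a polynomial in $\log R$ and a trigonometric polynomial in $\theta$. We use the same name with $r$ in place of $R$. With $L=\log R$,
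$$\Delta\big(R^mP(L)e^{ik\theta}\big)=R^{m-2}\big((\partial_L+m)^2-k^2\big)P(L)\,e^{ik\theta}.\tag{4}$$
Therefore $\Delta$ maps the terms of order $m$ *onto* the terms of order $m-2$.

### The inner problem

Let $\mathcal A_m$ be the space of smooth sections of $Q^*TN$ over $\mathbb R^2$ that have, in the chart at $p$, a termwise differentiable expansion as $R\to\infty$ in terms of orders $m,m-1,\dots$

The expansion of $Q$ itself begins at order $-1$. So $J-\Delta$ lowers orders by at least three.

**Lemma 4.** (i) *$J\mathcal A_2=\mathcal A_0$.*

(ii) *If $F\in\mathcal A_{-1}$ and $\int\langle F,\partial_kQ\rangle\,dy=0$ for $k=1,2$, then $F\in J\mathcal A_1$.*

*Proof.* Put $m=2$ in (i) and $m=1$ in (ii), and let $F\in\mathcal A_{m-2}$. By (4) we can solve $Jv=F$ formally at infinity. Borel's lemma gives $v\in\mathcal A_m$ such that $F-Jv$ is Schwartz. In case (ii), Green's formula gives $\int\langle Jv,\partial_kQ\rangle=0$, because $\partial_kQ\in\mathcal A_{-2}$. We may therefore assume that $F$ is Schwartz.

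Let $\mathcal K$ be the finite-dimensional space of Jacobi fields. By conformal invariance and the Fredholm alternative on $S^2$, a Schwartz section orthogonal to $\mathcal K$ is $J$ of a smooth section over $S^2$. Such a section lies in $\mathcal A_0$. It remains to arrange this orthogonality.

Let $\mathcal V=\{v\in\mathcal A_m: Jv\text{ is Schwartz}\}$. Each $v\in\mathcal V$ defines a functional $\ell_v(Z)=\int\langle Jv,Z\rangle$ on $\mathcal K$.

Suppose $Z\in\mathcal K$ vanishes to exact order $k$ at $\infty$, where $0\le k\le m$. Its leading term $R^{-k}Z_0(\theta)$ is harmonic. Then so is $R^kZ_0(\theta)$ if $k\ge1$, and so is $Z_0\log R$ if $k=0$. By (4) and Borel's lemma, this is the leading term of some $v\in\mathcal V$. Green's formula gives
$$\ell_v(Z)=\max(2k,1)\int_0^{2\pi}|Z_0|^2\,d\theta\ne0 .$$

So any $Z$ in the common kernel of the $\ell_v$ vanishes to order at least $m+1$. By admissibility it is a translation field. If $m=2$ it is zero, because $dQ(\infty)$ is injective and nonzero translation fields vanish to order exactly two.

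In both cases $Z\mapsto\int\langle F,Z\rangle$ vanishes on the common kernel. It therefore equals some $\ell_v$, and $F-Jv$ is orthogonal to $\mathcal K$. ∎

### The outer problem

Let $\mathcal B_m$ consist of the smooth $\mathbb R^n$-valued functions $w(t,x)$, defined for $x\ne0$ and $t$ in some interval $(0,T]$, which vanish for $r\ge2t$ and have an expansion
$$w\sim\sum_{k\ge m}r^kP_k(t,\log r,\theta)$$
in terms with coefficients in $\mathcal R$. This means that every derivative $\partial_t^a(r\partial_r)^b\partial_\theta^c$ of the remainder after order $k$ is $O(t^{-C}r^{k+1/2})$ on $r\le3t$, with $C=C(k,a,b,c)$.

Borel's lemma holds in this class. Multiply the $k$-th term by $\chi(r/t^{B_k})$. For large $k$, choose $B_k$ so large that its derivatives of order at most $k$ are bounded by $2^{-k}r^{k-1/2}$.

Write $\Box_g=-\partial_t^2+\Delta_g$.

**Lemma 5.** *For $i\ge1$ and $f\in\mathcal B_1$ there is $w\in\mathcal B_3$ such that $\Box_g(\lambda^iw)=\lambda^if$ on $r\le t$.*

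*Proof.* By (4) and Borel's lemma, we may subtract an approximate solution in $\mathcal B_3$ and assume that the expansion of $f$ is zero. Then $\lambda^if$ extends smoothly across $x=0$, and by zero to $t\le0$.

Let $\psi$ be the solution of $\Box_g\psi=\lambda^if$ that vanishes for $t\le0$. Energy estimates show that every derivative of $\psi$ is $O(t^{-C}\lambda^i)$. We construct a free wave with the same spatial 2-jet along $x=0$.

Choose five distinct unit vectors $\nu_a\in\mathbb R^2$. Let $d_a$ be the signed distance to the geodesic through $0$ with normal $\nu_a$. Then $|\nabla d_a|_g=1$, $\nabla d_a(0)=\nu_a$ and $|d_a|\le r$. Near the origin there is a smooth function $\Psi_a$ with
$$\Psi_a(0,0)=1,\qquad \Box_g\big(\Psi_a\mathbf 1_{\{t+d_a>0\}}\big)=0 .$$
This is the classical progressing wave. One solves the transport equations for a series in the powers $(t+d_a)_+^j$ and takes a Borel sum. The error is smooth and supported in $\{t+d_a\ge0\}$. After a cutoff it is removed by the forward solution, which is locally supported in the same set.

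For smooth functions $F_a$ vanishing on $(-\infty,0]$, put
$$\tilde\psi(t,x)=\sum_{a=1}^5\int_0^{t+d_a(x)}\Psi_a(t-s,x)F_a(s)\,ds .$$
This is a free wave near the origin. Let $h$ range over $1,\ x_1,\ x_2,\ x_1x_2,\ x_1^2-x_2^2$, and write $\partial_t^{-1}=\int_0^t$. Differentiation gives
$$\partial_t^{1-\deg h}\,h(\partial_x)\tilde\psi(t,0)=\sum_a h(\nu_a)F_a(t)+\sum_a\int_0^tk_{h,a}(t-s)F_a(s)\,ds$$
with smooth kernels $k_{h,a}$. The matrix $(h(\nu_a))$ is invertible, since a nonzero trigonometric polynomial of degree at most two has at most four zeros.

So the five conditions $h(\partial_x)(\psi-\tilde\psi)(t,0)=0$ form a Volterra system of the second kind. It commutes with $\partial_t$, and hence every derivative of its solution is $O(t^{-C}\lambda^i)$. By (3), the same holds for $\tilde\psi$ on $r\le2t$.

At $x=0$, the value, gradient and trace-free Hessian of $\psi-\tilde\psi$ vanish. The equation shows that its Laplacian vanishes there too. Take $w=\lambda^{-i}\chi(r/t)(\psi-\tilde\psi)$. ∎

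## 4. Matched expansions

Let $\mathrm{Exp}$ be the exponential map of an auxiliary metric on $N$ that is Euclidean in our chart near $p$. Thus $\mathrm{Exp}_qv=q+v$ for small $q$ and $v$. We seek formal solutions
$$u^{\rm in}=\mathrm{Exp}_{Q(y)}\sum_{j\ge2}\lambda^jv_j(t,y),\qquad u^{\rm out}=\sum_{i\ge1}\lambda^iw_i(t,x),$$
with $v_j\in\mathcal R\otimes\mathcal A_{j-1}$ (finite sums of products) and $w_i\in\mathcal B_{-i}$.

Pull $\lambda^2\mathcal T(u^{\rm in})$ back to $Q^*TN$ by $d\,\mathrm{Exp}$. Expand it in powers of $\lambda$, using $\partial_t|_x=\partial_t|_y-\kappa\Lambda$, $\partial_t\lambda^j=j\kappa\lambda^j$ and the Taylor series of $g(\lambda y)$. The coefficients of $\lambda^0$ and $\lambda^1$ vanish. The remaining equations, and the outer equations on $r\le t$, have the form
$$Jv_j=F_j,\qquad \Box_g(\lambda^iw_i)=\lambda^if_i.\tag{5}$$
Here $F_j$ depends only on the earlier $v_{j'}$, and $f_i$ only on the earlier $w_{i'}$.

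Say that
$$\lambda^ir^{j-i}P(t,\log r,\theta)=\lambda^jR^{j-i}P(t,\log R+\log\lambda,\theta)$$
has *bidegree* $(i,j)$. The expansions of $Q$ and of the $\lambda^jv_j$ at $R=\infty$ define an array $c^{\rm in}_{ij}$ of such terms, with $i\ge1$ and $j\ge0$. The entries with $j=0$ come from $Q$, and those with $j=1$ vanish. The expansions of the $\lambda^iw_i$ at $r=0$ define an array $c^{\rm out}_{ij}$.

**Proposition 6.** *The equations (5) have solutions with $c^{\rm in}_{ij}=c^{\rm out}_{ij}$ for all $i,j$. Moreover, $v_2$ is a combination of three fixed elements of $\mathcal A_1$ with coefficients $\kappa^2$, $\kappa'$ and $1$.*

*Proof.* **The first correction.** We have
$$F_2=\kappa^2D_\Lambda\Lambda Q-\kappa'\Lambda Q-\dot\tau,\qquad \dot\tau=\partial_s\big|_{s=0}\tau_{\delta+sg^{(2)}}(Q),$$
where $g^{(2)}$ is the quadratic Taylor term of $g$. The three fields lie in $\mathcal A_{-1}$. We check that each is orthogonal to $\partial_kQ$.

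Let $e=\frac12|\nabla Q|^2=O(R^{-4})$. Conformality gives
$$\langle\Lambda Q,\partial_kQ\rangle=y_ke,\qquad \langle D_\Lambda\Lambda Q,\partial_kQ\rangle=\Lambda(y_ke)+y_ke-\tfrac12\partial_k(R^2e).$$
Both integrate to zero by (1).

For any domain metric, $\langle\tau(Q),dQ\rangle$ is the divergence of the trace-free part of the metric pulled back by $Q$. This tensor vanishes at $s=0$, and its $s$-derivative is $O(R^{-2})$. Hence $\int\langle\dot\tau,\partial_kQ\rangle=0$. Lemma 4(ii), applied to each field, gives $v_2$.

**A triangular structure.** Write $g=dr^2+r^2G^2d\theta^2$, where $G=\sqrt{\det g}$ is smooth in $x$. In the chart, $\mathcal T(u)=\Box_gu+\Gamma(u)(\partial^\alpha u,\partial_\alpha u)$, and
$$r^2\Box_g=-r^2\partial_t^2+(r\partial_r)^2+(r\partial_r\log G)\,r\partial_r+(G^{-1}\partial_\theta)^2 .$$
The derivations $\partial_t$, $r\partial_r$ and $\partial_\theta$ preserve bidegrees, and products add them. Taylor terms of smooth functions of $x$ have bidegree $(0,l)$ with $l\ge0$.

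For a formal sum $c=\sum_{i\ge1,j\ge0}c_{ij}$ it follows that $r^2\mathcal T(c)=\sum_{i\ge1,j\ge0}S_{ij}(c)$, where $S_{ij}$ has bidegree $(i,j)$ and
$$S_{ij}(c)\text{ depends only on the }c_{i'j'}\text{ with }i'\le i,\ j'\le j.\tag{6}$$
Expansions commute with these operations. So for any choice of the profiles,
$$R^2\lambda^j(Jv_j-F_j)\sim\sum_iS_{ij}(c^{\rm in}),\qquad r^2\big(\Box_g(\lambda^iw_i)-\lambda^if_i\big)\sim\sum_jS_{ij}(c^{\rm out}).\tag{7}$$

**Induction.** Let $l\ge1$. Suppose that (5) has been solved for $j\le l+1$ and $i\le l-1$, and that the arrays agree in this rectangle. For $l=1$ this has just been done.

First choose $v_{l+2}\in\mathcal R\otimes\mathcal A_{l+1}$ so that $c^{\rm in}_{i,l+2}=c^{\rm out}_{i,l+2}$ for $i\le l-1$. This prescribes exactly its terms of order at least three. By (6) and the outer equations, $S_{i,l+2}(c^{\rm in})=0$ for $i\le l-1$.

By (7), $Jv_{l+2}-F_{l+2}$ then has no terms of positive order. Writing it with linearly independent coefficients in $\mathcal R$ shows that it lies in $\mathcal R\otimes\mathcal A_0$. Lemma 4(i) removes it by a correction in $\mathcal R\otimes\mathcal A_2$, which leaves the prescribed terms unchanged.

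Next set $\lambda^lw_l=\chi(r/t)\sum_{j\le l+2}c^{\rm in}_{lj}$. These are terms of order at most two. By (6) and the inner equations, $S_{lj}(c^{\rm out})=0$ for $j\le l+2$. By (7), the error in the $l$-th outer equation lies in $\lambda^l\mathcal B_1$. Lemma 5 removes it on $r\le t$ by a correction in $\mathcal B_3$, which again leaves the prescribed terms unchanged. ∎

From now on $c_{ij}$ denotes the common array.

## 5. The approximate solution

Trivialize $Q^*TN$ over $\mathbb R^2$ by an orthonormal frame that is parallel along rays from $0$. In this frame
$$J=(\partial_k+A_k)(\partial_k+A_k)+W,$$
where $A_k$ is skew, $W$ is symmetric, and
$$y\cdot A=0,\qquad|\partial^\alpha A|\lesssim\langle R\rangle^{-1-|\alpha|},\qquad|\partial^\alpha W|\lesssim\langle R\rangle^{-4-|\alpha|}.\tag{8}$$
These bounds follow inductively from $A_k(y)=\int_0^1s\,y^j\Omega_{jk}(sy)\,ds$, since the curvature $\Omega$ is quadratic in $dQ$. Below, $\partial_t$ is taken at fixed $x$, and $O(\lambda^\infty)$ means $O(\lambda^M)$ for every $M$.

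**Proposition 7.** *There is a smooth map $U=\mathrm{Exp}_{Q_\lambda}v$, equal to $p$ for $r\ge2t$, such that every derivative of $\mathcal T(U)$ is $O(\lambda^\infty)$ on $r\le t$. On $r\le3t$,*
$$\big|(\langle R\rangle\nabla_y)^\alpha(\kappa^{-1}\partial_t)^kv\big|\lesssim\varepsilon^2\langle R\rangle^{5/4}\qquad(|\alpha|+k\le2).\tag{9}$$

*Proof.* Write $f=\mathcal O(\lambda^\gamma)$ if $|\partial_{t,x}^\alpha f|\lesssim t^{-C_\alpha}\lambda^{\gamma-|\alpha|}$ for all $\alpha$. Define
$$v^M=\chi(r/\sqrt\lambda)\sum_{j=2}^M\lambda^jv_j+\big(1-\chi(r/\sqrt\lambda)\big)\Big(\sum_{i=1}^M\lambda^iw_i-Q_\lambda\Big).$$
In the following regions, all logarithms are bounded by powers of $1/t$.

- On $r\le2\sqrt\lambda$ we have $\lambda^jv_j=O(t^{-C}(\lambda\langle R\rangle)^j)$, also after applying $\partial_t$ and $\langle R\rangle\nabla_y$. Here $\lambda\langle R\rangle\lesssim\sqrt\lambda$. By (5) and Taylor's theorem, the truncated inner map satisfies $\lambda^2\mathcal T=\mathcal O(\lambda^{M/2})$.
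- On $r\ge\sqrt\lambda$ we have $\lambda^iw_i=O(t^{-C}(\lambda/r)^i)$, also after applying $\partial_t$ and $r\nabla_x$. So the truncated outer map satisfies $r^2\mathcal T=\mathcal O(\lambda^{M/2})$ for $r\le t$.
- In the overlap, $c_{ij}=\mathcal O(\lambda^{(i+j)/2})$. Both truncated maps equal $\sum_{i,j\le M}c_{ij}+\mathcal O(\lambda^{M/2})$.

Consequently
$$\mathcal T(\mathrm{Exp}_{Q_\lambda}v^M)=\mathcal O(\lambda^{M/2-2})\ \text{ on }r\le t,\qquad v^{M+1}-v^M=\mathcal O(\lambda^{M/2}).$$
Set
$$v=v^2+\sum_{M\ge2}\chi(t/t_M)\,(v^{M+1}-v^M).$$
Choose $t_M\downarrow0$ so fast that the $M$-th summand is defined and its derivatives of each order $k\le M$ are at most $2^{-M}\lambda^{M/2-1-k}$. Then $v-v^M=\mathcal O(\lambda^{M/2})$ for every $M$. This proves the statement about $\mathcal T(U)$.

It suffices to prove (9) for $v^M$ with one large $M$. The term $\lambda^2v_2$ satisfies it by Proposition 6. The other inner terms are $O(t^{-C}\lambda^{5/2}\langle R\rangle)$. Since $c_{i1}=0$, the outer expression is
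$$\sum_{i\le M}(\lambda^iw_i-c_{i0})+O(R^{-M-1})=O(t^{-C}\lambda^2R),$$
and $t^{-C}\le R^{1/4}$ in that region. The same estimates hold with the derivatives in (9). ∎

On $r\le3t$ we have
$$\langle R\rangle\lesssim|\log t|/\varepsilon.\tag{10}$$
By (9) and (10), the left side of (2), with $U$ in place of $u$, is $O(\varepsilon^{3/4}|\log t|^C)=O(\lambda^{1/2})$.

## 6. The linearized equation

Transport the frame of $Q_\lambda^*TN$ along $U_s=\mathrm{Exp}_{Q_\lambda}(sv)$, $0\le s\le1$, using the Levi-Civita connection of $N$. This identifies sections of $U^*TN$ with $\mathbb R^n$-valued functions. We seek $u=\exp_U\phi$.

All functions $\phi$ below are supported in $r\le2t$, so only the coefficients on $r\le3t$ matter. Unmarked norms are those of $L^2(dx)$.

The wave map equation is semilinear, and
$$(d\exp)^{-1}\mathcal T(\exp_U\phi)=\mathcal T(U)-P\phi+\mathcal N(\phi),\tag{11}$$
$$P\phi=-\nabla^\alpha\nabla_\alpha\phi-\mathrm{Rm}(\phi,\partial^\alpha U)\partial_\alpha U .$$
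Here $\nabla_\alpha$ is the connection pulled back by $U$. For small $|\phi|$, the remainder $\mathcal N$ is a quadratic form in $(\phi,\partial_{t,x}\phi)$. Its coefficients are smooth in $(t,x,\phi)$, and each of their derivatives is bounded by a power of $1/\lambda$.

Put $n_\sigma=\|\phi\|_{H^{\sigma+1}}+\|\phi_t\|_{H^\sigma}$. For small $n_2$, the Moser estimates give
$$\|\mathcal N(\phi)\|_{H^\sigma}\lesssim\lambda^{-C_\sigma}n_2\,n_\sigma\qquad(\sigma\ge2).\tag{12}$$

### Reduction to a model operator

Let $D_k=\partial_k+\lambda^{-1}A_k(x/\lambda)$ and $W_\lambda=\lambda^{-2}W(x/\lambda)$. Define
$$P_0\phi=\phi_{tt}-D_j(g^{jk}D_k\phi)-W_\lambda\phi,$$
$$\eta=\frac{8\kappa^2r^2}{1+16\kappa^2r^2},\qquad \|\phi\|_*^2=\|\phi_t\|^2+\int(\varepsilon^2+\eta)|D\phi|^2\,dx+\kappa^2\|\phi\|^2 .$$
On $r\le3t$ we have $r^2\lesssim t^2\eta$ and $\eta|W_\lambda|\lesssim\kappa^2$. We claim that
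$$\|(P-P_0)\phi\|\lesssim\kappa\|\phi\|_*.\tag{13}$$

The connection of $Q_\lambda$ has no time component, because $y\cdot A=0$. The connection of $U$ differs from it by
$$B_\alpha=\int_0^1\mathrm{Rm}(\partial_sU_s,\partial_\alpha U_s)\,ds,$$
written in the transported frame. By (9),
$$|\partial_sU_s|\lesssim\varepsilon^2\langle R\rangle^{5/4},\quad \lambda|\partial_xU_s|\lesssim\langle R\rangle^{-2}+\varepsilon^2\langle R\rangle^{1/4},\quad \kappa^{-1}|\partial_tU_s|\lesssim\langle R\rangle^{-1}+\varepsilon^2\langle R\rangle^{5/4}.$$
One more derivative costs at most $1/\lambda$. With (10), this gives $|B|\lesssim\varepsilon\kappa$ and $|\partial_{t,x}B|\lesssim\kappa^2$.

Similarly, the potential in $P$ differs from the one in $P_0$ by at most a constant times
$$\lambda^{-2}\big(\varepsilon^2\langle R\rangle^{-7/4}+\varepsilon^4\langle R\rangle^{1/2}\big)+|\partial_tU|^2+r^2|\partial_xU|^2\lesssim\kappa^2 .$$
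The volume factor of $g$ contributes $O(r)D\phi$. Hence
$$|(P-P_0)\phi|\lesssim\varepsilon\kappa|\phi_t|+(\varepsilon\kappa+r)|D\phi|+\kappa^2|\phi|,$$
which proves (13).

### Unstable modes

The negative spectrum of $-J$ on $L^2(\mathbb R^2)$ is discrete, because $W$ decays. It is finite, because the quadratic form is conformally invariant and $Q$ has finite Morse index on $S^2$.

Let $Y_1,\dots,Y_d$ be orthonormal eigenfunctions spanning the negative subspace, with $JY_a=\mu_a^2Y_a$ and $\mu_a>0$. They decay exponentially, with all derivatives. Put
$$Y_{a,\lambda}=\lambda^{-1}Y_a(x/\lambda),\quad \beta_a=\langle\phi,Y_{a,\lambda}\rangle_{L^2},\quad \zeta_a=\mu_a\beta_a/\lambda,\quad z_a^\pm=\beta_a'\pm\zeta_a,$$
$$\mathcal M^2=\|\phi\|_*^2+|z^+|^2+|z^-|^2 .$$

**Proposition 8.** *There is a quadratic functional $\mathcal E(t)$ of $(\phi,\phi_t)$ such that, for small $t$,*
$$\mathcal M^2\lesssim\mathcal E+|z^+|^2,\tag{14}$$
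$$\mathcal E'\le C\big(\kappa\mathcal M^2+\|P\phi\|\mathcal M\big),\tag{15}$$
$$(|z^+|^2)'\ge c\lambda^{-1}|z^+|^2-C\big(\kappa\mathcal M^2+\|P\phi\|\mathcal M\big).\tag{16}$$
*At any time when $\phi=0$, we have $\mathcal E\lesssim\|\phi_t\|^2$.*

*Proof.* Let $b=\chi(8\kappa r)\,\kappa x$ and $V=\partial_t+b\cdot\partial_x$. Then $4|b|^2\le\eta<\frac12$. Since $b$ is radial, $b\cdot\partial_x=b\cdot D$. Define
$$q=g^{jk}D_j\phi\cdot D_k\phi-W_\lambda\phi\cdot\phi,\qquad I=\int\Big(\tfrac12|\phi_t|^2+\phi_t\cdot(b\cdot D\phi)+\tfrac12q\Big)dx .$$

**Step 1: the derivative of $I$.** Integration by parts gives
$$I'=\langle P_0\phi,V\phi\rangle+\int\Big(\phi_t\cdot(b_t\cdot D\phi)-\tfrac12(\operatorname{div}b)|\phi_t|^2+\tfrac12(Vg^{jk})D_j\phi\cdot D_k\phi+\tfrac12\Theta\Big)dx,$$
where
$$\Theta=2g^{jk}[V,D_j]\phi\cdot D_k\phi-(VW_\lambda)\phi\cdot\phi+q\operatorname{div}b .$$
We have $|b_t|\lesssim\kappa\sqrt\eta$, $|\partial_xb|\lesssim\kappa$ and $|Vg^{jk}|\lesssim|b|r\lesssim\eta$.

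On $\kappa r\le\frac18$ we have $Vy=0$, and hence
$$[V,D_j]=-\kappa D_j,\qquad VW_\lambda=-2\kappa W_\lambda,\qquad\operatorname{div}b=2\kappa .$$
So $\Theta=0$ there. On $\kappa r\ge\frac18$ we have $\eta\gtrsim1$, and (8) gives $|\Theta|\lesssim\kappa(|D\phi|^2+\kappa^2|\phi|^2)$. With (13) we obtain
$$|I'|\lesssim\kappa\|\phi\|_*^2+\|P\phi\|\,\|\phi\|_*.\tag{17}$$

**Step 2: coercivity.** Let $H(\phi)=\int(|D\phi|^2-W_\lambda\phi\cdot\phi)$ and $m=\sqrt{1-\eta}$. Since $|\Delta m|+\eta|W_\lambda|\lesssim\kappa^2$,
$$H(\phi)=H(m\phi)+\int\eta|D\phi|^2+O(\kappa^2\|\phi\|^2).$$
The spectral theorem and the bound $\|(1-m)Y_{a,\lambda}\|\lesssim\varepsilon^2$ give
$$H(m\phi)\ge-\sum_a\mu_a^2\lambda^{-2}\langle m\phi,Y_{a,\lambda}\rangle^2\ge-2|\zeta|^2-C\kappa^2\|\phi\|^2 .$$
We also have the trivial bound $H(\phi)\ge\|D\phi\|^2-C\lambda^{-2}\|\phi\|^2$. Averaging the two lower bounds for $H(\phi)$ with weights $1-\varepsilon^2$ and $\varepsilon^2$ yields
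$$H(\phi)\ge\int\big((1-\varepsilon^2)\eta+\varepsilon^2\big)|D\phi|^2-2|\zeta|^2-C\kappa^2\|\phi\|^2 .$$
Next, $\int q=H(\phi)+O(t^2)\int\eta|D\phi|^2$. The cross term in $I$ is at most $\frac14\|\phi_t\|^2+\frac14\int\eta|D\phi|^2$ in absolute value. So for a large constant $C_1$,
$$\|\phi\|_*^2\lesssim I+C_1\kappa^2\|\phi\|^2+|\zeta|^2.\tag{18}$$

**Step 3: the modes.** We have $\|\partial_t^kY_{a,\lambda}\|\lesssim\kappa^k$ for $k\le2$, and $\|D_j((g^{jk}-\delta^{jk})D_kY_{a,\lambda})\|\lesssim1$. Therefore
$$\beta_a''=\mu_a^2\lambda^{-2}\beta_a+O(\|P\phi\|+\kappa\|\phi\|_*),$$
and so
$$(z_a^\pm)'=\pm\mu_a\lambda^{-1}z_a^\pm+O(\|P\phi\|+\kappa\mathcal M).\tag{19}$$

Set $\mathcal E=I+C_1\kappa^2\|\phi\|^2+|z^-|^2$. Since $|\zeta|^2\le\frac12(|z^+|^2+|z^-|^2)$, (18) gives (14). The estimates (17) and (19), together with $|(\kappa^2\|\phi\|^2)'|\lesssim\kappa\|\phi\|_*^2$, give (15) and (16). The last assertion is immediate from the definition. ∎

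### Higher derivatives

Clearly $n_0\lesssim\lambda^{-1}\mathcal M$. For $\sigma\ge1$ and $s\le t$ we claim, with constants independent of $s$, that
$$n_\sigma(t)\lesssim n_\sigma(s)+\sup_{[s,t]}\lambda^{-C_\sigma}n_{\sigma-1}+\int_s^t\|P\phi\|_{H^\sigma}.\tag{20}$$

Let $\psi=\partial_x^\gamma\phi$ with $|\gamma|=\sigma$. The principal coefficients of $P$ are uniformly smooth, and each derivative of the other coefficients is bounded by a power of $1/\lambda$. Hence
$$\|P\psi\|\lesssim\|P\phi\|_{H^\sigma}+n_\sigma+\lambda^{-C}n_{\sigma-1}.$$
Define the covariant energy by
$$e_\gamma^2=\int\big(|\nabla_t\psi|^2+g^{jk}\nabla_j\psi\cdot\nabla_k\psi\big)\,d\mathrm{vol}_g .$$
The connection is metric and $[\nabla_t,\nabla_j]$ has order zero, so $e_\gamma'\lesssim\|P\psi\|+\lambda^{-C}\|\psi\|$. Finally, $\sum_\gamma e_\gamma$ and $n_\sigma$ are comparable up to an error $\lambda^{-C}n_{\sigma-1}$. Gronwall's inequality gives (20).

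## 7. The exact solution

Use Seeley's extension operator in the variable $x/t$ to extend $\mathcal T(U)|_{r\le t}$ to a smooth function $\Xi$ supported in $r\le2t$. Every derivative of $\Xi$ is $O(\lambda^\infty)$. By (11), it suffices to solve
$$P\phi=\Xi+\mathcal N(\phi)\tag{21}$$
with $\phi$ supported in $r\le2t$ and every derivative of $\phi$ of size $O(\lambda^\infty)$.

**A weight.** On a small interval $(0,T]$, choose a positive, continuous, nonincreasing function $K(t)$. Let it tend to infinity as $t\to0$ so slowly that
$$K(t)\le1/t,\qquad\|\Xi(t)\|_{H^2}\le\lambda^{K(t)+1}.$$
Put $\rho(t)=\exp(-\int_t^TK\kappa)$. Then
$$\rho'=K\kappa\rho,\qquad\rho\ge\lambda^{K(t)},\qquad\rho=O(\lambda^\infty).$$
For every $C$, the function $\lambda^{-C}\rho$ is increasing near $0$.

**Data at time $s$.** Fix a small $t_0$ and let $0<s<t_0$. For $z\in\mathbb R^d$ with $|z|\le\lambda(s)^{1/4}\rho(s)$, solve (21) forward from
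$$\phi(s)=0,\qquad\phi_t(s)=\sum_ac_a\,\chi(r/s)\,Y_{a,\lambda(s)} .$$
Choose $c$ so that $z^+(s)=z$. This is possible because the linear map $c\mapsto z^+(s)$ is close to the identity. At time $s$ we have $\mathcal E\lesssim\lambda^{1/2}\rho^2$ and $n_\sigma\lesssim\lambda^{-\sigma}\rho$.

By the local theory of semilinear wave equations, the solution is smooth, depends continuously on $z$, and continues while $n_2$ stays small. By finite speed of propagation it is supported in $r\le2t$.

**Bootstrap.** Consider the maximal interval in $[s,t_0]$, starting at $s$, on which
$$\mathcal E\le\rho^2,\qquad n_2\le\rho^{2/3},\qquad|z^+|\le\lambda^{1/4}\rho.\tag{22}$$
On this interval $\mathcal M\lesssim\rho$ by (14). By (12),
$$\|P\phi\|_{H^2}\le\lambda\rho+C\lambda^{-C}\rho^{4/3}\le\rho .$$
Then (15) gives
$$\mathcal E(t)\le C\lambda(s)^{1/2}\rho(s)^2+C\int_s^t\kappa\rho^2\le C\Big(\lambda(t)^{1/2}+\frac1{K(t)}\Big)\rho(t)^2\le\tfrac12\rho(t)^2 .$$
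Applying (20) with $\sigma=1$ and $\sigma=2$ gives $n_2\le C\lambda^{-C}\rho\le\frac12\rho^{2/3}$. The smallness required of $t_0$ does not depend on $s$ or $z$.

So only the last condition in (22) can fail. Whenever $|z^+|=\lambda^{1/4}\rho$, (16) gives
$$\big(|z^+|^2-\lambda^{1/2}\rho^2\big)'\ge\Big(c\lambda^{-1/2}-C\kappa-(2K+\tfrac12)\kappa\lambda^{1/2}\Big)\rho^2>0 .$$

Suppose that for every $z$ this boundary is reached at some first time $t_z<t_0$. The strict inequality makes $t_z$ continuous in $z$, and $t_z=s$ on the boundary of the ball of parameters. After rescaling that ball, the map
$$z\longmapsto \frac{z^+(t_z)}{|z^+(t_z)|}$$
is a retraction of the closed unit ball onto its boundary. This contradicts Brouwer's theorem. Hence some solution $\phi_s$ satisfies (22) on all of $[s,t_0]$. If $d=0$, no shooting is needed.

**The limit $s\to0$.** We have $n_2=O(\lambda^\infty)$ uniformly in $s$. So (12) gives
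$$\|P\phi_s\|_{H^\sigma}\lesssim\|\Xi\|_{H^\sigma}+n_\sigma .$$
By (20), Gronwall's inequality and induction on $\sigma$, we get $n_\sigma=O(\lambda^\infty)$ for every $\sigma$, uniformly in $s$. Equation (21) then bounds all time derivatives in the same way.

By the Arzelà–Ascoli theorem, a sequence $\phi_s$ with $s\to0$ converges locally in $C^\infty$ to a solution $\phi$ of (21) on $(0,t_0]$. Every derivative of $\phi$ is $O(\lambda^\infty)$.

The map $u=\exp_U\phi$ is smooth, equals $p$ for $r\ge2t$, and is a wave map on $r\le t$. It satisfies (2) because $U$ does. This proves Theorem 1. ∎
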